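\documentclass[10pt, a4paper]{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title{The $SL_2$-orbit theorem for harmonic bundles\\ and TERP-structures}
\author{Claude}
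\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We extend the $SL_2$-orbit theorem of Schmid and Cattani--Kaplan--Schmid, in any
number of variables, from Hodge structures to twistor structures. Near a normal
crossing divisor, a unipotent tame harmonic bundle is obtained from a nilpotent
orbit of Hodge structures by a unitary loop with a convergent expansion. The proof
combines an Iwasawa factorization with the filtration of a matrix algebra by
highest weights. As a consequence, the harmonic map of a semisimple integral local
system with unipotent local monodromy stays locally in finitely many Siegel sets,
as a period map does. We also obtain a convergent expansion of the new
supersymmetric index.
\end{abstract}

\tableofcontents

\section{Introduction}\label{c1}

This paper is about the degeneration of twistor structures. These are the vector
bundles on $\PP^1$ which Simpson \cite{Si} proposed as a generalization of Hodge
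structures. A variation of polarized pure twistor structures is the same as a
harmonic bundle. The TERP-structures of singularity theory and $tt^*$ geometry
are twistor structures with additional data.

The central result on degenerating Hodge structures is the $SL_2$-orbit theorem,
due to Schmid \cite{Sch} in one variable and to Cattani, Kaplan and Schmid
\cite{CKS} in general. Simpson asked in \cite[chapter 6]{Si} for a degeneration
theory of harmonic bundles along these lines. Several consequences of the theorem
have since been generalized by other means. Mochizuki \cite{Mo1}\cite{Mo2}
constructed the limit mixed twistor structure and proved the norm estimates.
Hertling and Sevenheck \cite{HS} carried the correspondence between nilpotent
orbits and polarized mixed Hodge structures over to TERP-structures. Mochizuki
\cite{Mo3} completed this correspondence, treated several variables, and showed
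that a twistor nilpotent orbit agrees to leading order with a nilpotent orbit of
Hodge structures.

Our purpose is to prove the $SL_2$-orbit theorem itself. Consider a tame harmonic
bundle on $(\Delta^*)^n$ which is \emph{unipotent}, that is, the residues of its
Higgs field are nilpotent and its parabolic structure is trivial. Write the
coordinates as $q_j=e^{2\pi it_j}$ with $t=x+iy$, and let $N_1,\dots,N_n$ be the
logarithms of the monodromy. We work in the sector $y_1\geq\dots\geq y_n\gg0$ and
put
\[
u_j=y_{j+1}/y_j\quad(y_{n+1}=1),\qquad v_j=y_j^{\,d}q_j ,
\]
where $d$ is twice the rank. Let $V(t)$ be the twistor structure at $t$.

\begin{theorem}[see theorem \ref{main}]\label{intro1}
There is a nilpotent orbit $e^{\sum t_jN_j}F$ of complex Hodge structures such that
\[
V(t)=e^{\sum x_jN_j}\,g(u,v)\,R\bigl(e^{i\sum y_jN_j}F\bigr).
\]
Here $R$ is the Rees construction, and $g$ is a unitary loop which is real
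analytic in $(u,v)$ up to and including the boundary of the sector. The same holds
for the nilpotent orbit of any polarized mixed twistor structure. If all $u_j$ are
small, then the nilpotent orbit on the right can be replaced by an $SL_2^n$-orbit.
\end{theorem}

The full statement also bounds the weights which can occur in each Taylor
coefficient of $g$. The effect of these bounds is easiest to see on the harmonic
metric $h$. The weight filtrations of $N_1$, $N_1+N_2,\dots$ have a common
splitting $\bigoplus_{\ell\in\Z^n}H(\ell)$ on the space of flat sections.

\begin{theorem}[see theorem \ref{main}]\label{intro2}
For $a\in H(\ell)$ and $b\in H(m)$,
\[
h\bigl(e^{\sum x_jN_j}a,\,e^{\sum x_jN_j}b\bigr)
=\prod_{j=1}^n\Bigl(\frac{y_j}{y_{j+1}}\Bigr)^{\min(\ell_j,m_j)}\cdot f_{ab}(u,v),
\]
where $f_{ab}$ is real analytic up to and including the boundary.
\end{theorem}

The norm estimates give only an upper bound with the exponents $(\ell_j+m_j)/2$.
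The passage from the mean to the minimum is what reduction theory needs. We use it
to extend a theorem of Bakker, Klingler and Tsimerman \cite{BKT} on period maps to
local systems which carry no Hodge structure.

\begin{corollary}[see corollary \ref{siegel}]
The harmonic map of a semisimple integral local system with unipotent local
monodromy on a smooth quasi-projective variety has local lifts with image in
finitely many Siegel sets. As a map to the arithmetic quotient, it is definable in
$\R_{\mathrm{an,exp}}$.
\end{corollary}

The classical proofs analyze a system of nonlinear differential equations. For
twistor nilpotent orbits in one variable, the corresponding system is Nahm's, whose
asymptotics were studied by Kronheimer \cite{Kr}. We proceed differently. After a
rescaling, the degeneration becomes an analytic family of pure twistor structures,
and $g$ comes from an Iwasawa factorization. Let $\fs\cong\mathfrak{sl}_2$ be the
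Lie algebra attached to one wall of the sector. Consider the power series whose
$k$-th coefficient lies in representations of $\fs$ of highest weight at most $k$.
They form an algebra which contains the data of the rescaled family. The key point
is that the Casimir operator of $\fs$ is an endomorphism of the twistor structure
on the wall. For this reason the factorization does not leave the algebra.

Several ingredients are borrowed. The rescaling and the normal form follow the
Hodge case \cite{Ka}\cite{CK}, and the splitting in lemma \ref{normal} imitates
Deligne's \cite{De}. Casimir operators and the Clebsch--Gordan rule already control
the recursions in \cite{Sch}. Loop groups were applied to harmonic bundles in
\cite{Da} and to $tt^*$ geometry in \cite{HS} and \cite{DGR}. We quote two results
without proof: the theorem of \cite{CKS} for split Hodge structures (theorem
\ref{cks}) and Mochizuki's limit theorem (theorem \ref{mochizuki}).

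Harmonic bundles which do not become unipotent and tame on a finite covering are
reached only through their limit nilpotent orbits. The Torelli problem and the
purity of quantum cohomology, both raised in \cite{HS}, are not settled here.

\bigskip

\textbf{Notations:} We put $\sigma(z)=-1/\overline z$ and $N(t)=\sum t_jN_j$.
The sector is $\Sigma_c=\{t\in\C^n\mid y_1\geq\dots\geq y_n\geq c\}$, and
$s_j=\sqrt{u_j}$, so that $y_j=(s_j\cdots s_n)^{-2}$. For $\ell,m\in\Z^n$, the
expressions $|\ell|$, $\min(\ell,m)$, $\ell^+=\max(\ell,0)$ and $m\leq\ell$ are
meant componentwise, and $u^\ell=\prod u_j^{\ell_j}$.

\section{Nilpotent orbits of Hodge structures}\label{c2}

This chapter collects what we need from the classical theory. Let $H$ be a finite
dimensional complex vector space with a nondegenerate hermitian form $S$. A
decreasing filtration $F$ is a \emph{polarized Hodge structure} if there is an
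orthogonal decomposition $H=\bigoplus H^p$ such that
$F^p=\bigoplus_{p'\geq p}H^{p'}$ and $(-1)^pS$ is positive definite on $H^p$.

\begin{definition}\label{lefschetz}
A polarized Lefschetz module consists of a grading $H=\bigoplus H_k$ with
$S(H_k,H_l)=0$ for $k+l\neq0$ and of commuting $S$-skew endomorphisms
$N_1,\dots,N_n$ of degree $-2$ with the following property. If
$F^p=\bigoplus_{k\geq2p}H_k$, then $e^{iN(y)}F$ is a polarized Hodge structure for
all $y\in\R_{>0}^n$.
\end{definition}

This is a split nilpotent orbit in which $H_k$ has Hodge type
$(\lfloor k/2\rfloor,\lceil k/2\rceil)$. Let $Y_n$ and $P$ act on $H_k$ by $k$ and
by $\lfloor k/2\rfloor$.

\begin{theorem}\label{cks}
\textup{\cite[theorem 4.20]{CKS}, see also \cite[theorem 0.5]{KNU}.}
There are commuting semisimple $S$-skew endomorphisms $Y_1,\dots,Y_n$ with integer
eigenvalues, the last one as above, with the following properties. Put
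$\tau=\prod_js_j^{Y_j}$.
\begin{enumerate}
\item $[Y_j,N_i]=-2N_i$ for $i\leq j$. For all $y_1,\dots,y_j>0$, the endomorphism
$Y_j$ splits the weight filtration $W^j$ of $y_1N_1+\dots+y_jN_j$. In particular,
these two endomorphisms belong to an $\mathfrak{sl}_2$-triple.
\item Let $\widehat N_j$ be the component of $N_j$ which commutes with
$Y_1,\dots,Y_{j-1}$. The pairs $(\widehat N_j,Y_j-Y_{j-1})$, where $Y_0=0$, define
a representation of $SL_2^n$, and $e^{i\widehat N(y)}F$ is a polarized Hodge
structure for all $y\in\R^n_{>0}$.
\item For small $u$ there is an isometry $g^H$ with
$e^{iN(y)}F=g^He^{i\widehat N(y)}F$. It is a convergent power series in $u$, and
$\tau^{-1}g^H\tau$ is a convergent power series in $s$ with constant term $1$.
\end{enumerate}
\end{theorem}

The cited statements concern real Hodge structures. We apply them to the real
vector space underlying $H$, with the form $\Re S$. The resulting objects are
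canonical, so they commute with multiplication by $i$.

We write $H(\ell)$ for the joint eigenspaces of the $Y_j$, and $f_{[\ell]}$ for the
components of $f\in\End H$ with respect to the $\ad Y_j$. Thus
$\Ad(\tau^{-1})f=\sum s^{-\ell}f_{[\ell]}$. By part 1,
\begin{equation}\label{lowest}
[f,N_1]=\dots=[f,N_j]=0\quad\Longrightarrow\quad
f_{[\ell]}=0\ \text{ whenever }\ell_j>0 .
\end{equation}
It follows that $M_i(s):=\Ad(\tau^{-1})(y_iN_i)$ is a polynomial in
$s_1,\dots,s_{i-1}$. The $M_i(s)$ commute, and we put $M(s)=\sum_iM_i(s)$.

\begin{lemma}\label{faces}
The filtration $e^{iM(s)}F$ is a polarized Hodge structure for every $s\in\R^n$.
\end{lemma}

\begin{proof}
Let $J=\{j_1<\dots<j_k\}$ consist of $n$ and of all $j$ with $s_j=0$. Put $j_0=0$
and
\[
\tau'=\prod_{m\notin J}s_m^{Y_m},\qquad
N'_a=\sum_{j_{a-1}<i\leq j_a}\Bigl(\prod_{m\geq i,\ m\notin J}s_m^{-2}\Bigr)N_i .
\]
Let $N''_a$ be the component of $N'_a$ which commutes with
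$Y_{j_1},\dots,Y_{j_{a-1}}$. Then $M(s)=\Ad(\tau')^{-1}\sum_aN''_a$, and $\tau'$ is
an isometry which fixes $F$.

The $N'_a$ define a polarized Lefschetz module whose weight filtrations are the
$W^{j_a}$. Theorem \ref{cks} attaches to it endomorphisms $Y'_a$ and
$\widehat N'_a$. Each of the systems $(Y'_a)$ and $(Y_{j_a})$ identifies $H$ with
the multigraded space of these filtrations, compatibly with $S$ and $Y_n$. The map
induced by $N'_a$ corresponds to $\widehat N'_a$ under the first identification and
to $N''_a$ under the second. Hence $\sum N''_a$ is conjugate to
$\sum\widehat N'_a$ by an isometry which fixes $F$, and part 2 of theorem \ref{cks}
applies.
\end{proof}

\section{Twistor structures and loops}\label{c3}

\begin{definition}
A twistor is a holomorphic vector bundle $V$ on $\PP^1$ with a nondegenerate
sesquilinear pairing $S:V_z\times V_{\sigma(z)}\to\C$. We require that
$S(b,a)=\overline{S(a,b)}$ and that $S(a(z),b(\sigma z))$ is holomorphic in $z$ for
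holomorphic local sections $a,b$. The twistor is polarized pure if $V$ is trivial
and $S$ is positive definite on $H^0(\PP^1,V)$. In that case, evaluation transports
this form to a hermitian metric $h_z$ on each fibre $V_z$.
\end{definition}

Let $A=\{\frac12<|z|<2\}$. The adjoint of an endomorphism $f$ of $V_{|A}$ is
defined by $S(fa,b)=S(a,f^\dagger b)$. For an automorphism $\gamma$ of $V_{|A}$ we
define a new extension $\gamma V$ of $V_{|A}$ to $\PP^1$. Its sections over
$|z|<2$ are those of $V$ multiplied by $\gamma$, and its sections over
$|z|>\frac12$ are those of $V$ multiplied by $(\gamma^\dagger)^{-1}$. This is again
a twistor. By duality, an extension is determined by its sections over $|z|<2$. If
$\gamma$ is \emph{unitary}, i.e., $\gamma^\dagger\gamma=1$, then $\gamma$ is an
isomorphism from $V$ to $\gamma V$.

From now on let $V_{|A}=H\times A$, with the constant pairing $S$. We use the Banach
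algebra of loops
\[
\cW=\Bigl\{f=\sum_{m\in\Z}f_mz^m\ \Big|\ f_m\in\End H,\
\sum2^{|m|}\|f_m\|<\infty\Bigr\}.
\]
A filtration $F$ defines the Rees twistor $R(F)$, whose sections over $\C$ are
$\sum_pz^{-p}F^p\otimes\cO$. It is polarized pure if and only if $F$ is a polarized
Hodge structure, and then its global sections are $\bigoplus z^{-p}H^p$. For the
filtration of definition \ref{lefschetz}, $R(F)$ is generated by $z^{-P}H$ at $0$
and by $z^{Y_n-P}H$ at $\infty$.

Let $\cP$ be the set of polarized pure extensions of $H\times A$ which have an
orthonormal global frame given by an invertible element of $\cW$. It contains the
polarized Hodge structures and is stable under unitary loops. For $V\in\cP$ and
$f\in\cW$, let $\sum f_mz^m$ be the matrix of $f$ in such a frame, and put
\[
\|f\|_V=\sum2^{|m|}\|f_m\|,\qquad \Lambda_Vf=\tfrac12f_0+\sum_{m>0}f_mz^m .
\]
Here $\|f_m\|$ is the operator norm. Neither $\|\cdot\|_V$ nor the operator
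$\Lambda_V$ on $\cW$ depends on the choice of the frame. The matrix of $f^\dagger$
is $\sum\overline{f_m}^{\,tr}(-z)^{-m}$.

The following is the Iwasawa factorization near the identity (compare
\cite[chapter 8]{PS}).

\begin{lemma}\label{iwasawa}
Let $V\in\cP$ and $\gamma\in\cW^\times$ with
$\|\gamma^\dagger\gamma-1\|_V<\frac3{16}$. The equation
\begin{equation}\label{fixed}
\beta=\Lambda_V(\gamma^\dagger\gamma-1-\beta^\dagger\beta)
\end{equation}
has a unique solution with $\|\beta\|_V\leq\frac14$. The loop
$\eps_V(\gamma):=\gamma(1+\beta)^{-1}$ is unitary, and
$\gamma V=\eps_V(\gamma)V\in\cP$. It depends real analytically on $\gamma$ and on the
frame of $V$. For unitary $\eta\in\cW$,
\begin{equation}\label{natural}
\eps_{\eta V}(\eta\gamma\eta^{-1})=\eta\,\eps_V(\gamma)\,\eta^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
The right hand side of \eqref{fixed} maps the closed ball of radius $\frac14$ into
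its interior, with Lipschitz constant $\frac12$. This gives existence and
uniqueness, and hence \eqref{natural}. Analyticity follows from the implicit
function theorem.

If $f^\dagger=f$, then $\Lambda_Vf+(\Lambda_Vf)^\dagger=f$. Therefore \eqref{fixed}
implies $(1+\beta)^\dagger(1+\beta)=\gamma^\dagger\gamma$, and $\eps_V(\gamma)$ is
unitary. Finally, $1+\beta$ is an automorphism of $V$ over $|z|<2$, so
$(1+\beta)V=V$.
\end{proof}

\section{Degenerations and their normal form}\label{c4}

Let $V'$ be a holomorphic bundle on $\C^*$ with a pairing $S$ as above and with
commuting nilpotent $S$-skew endomorphisms $N_1,\dots,N_n$. Let $\cL$ be a locally
free sheaf on $\C\times\Delta^n$ which extends the pull-back of $V'$ to
$\C^*\times\Delta^n$. Suppose that $\cL$ is stable under the operators
\begin{equation}\label{horizontal}
z\Bigl(q_j\partial_{q_j}+\frac{N_j}{2\pi i}\Bigr).
\end{equation}
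Denote by $V(t)$ the twistor which extends $V'$ and has the sections
$e^{N(t)}\cL_{|q}$ over $\C$. Denote by $V^{\lim}$ the twistor with the sections
$\cL_{|q=0}$. On $V^{\lim}$, the $N_j$ have at most simple poles at $0$ and
$\infty$.

\begin{definition}
These data are an admissible degeneration if $V^{\lim}$ is a polarized mixed
twistor structure. This means that it has an increasing filtration $W$ by
subbundles such that
\begin{enumerate}
\item $\Gr^W_k$ is a sum of copies of $\cO_{\PP^1}(k)$,
\item $N_jW_k\subset W_{k-2}$ over $\C^*$,
\item $S(W_k,W_l)=0$ for $k+l<0$, and $S$ induces a nondegenerate pairing on
$\Gr^WV^{\lim}$,
\item $e^{iN(y)}\Gr^WV^{\lim}$ is polarized pure for all $y\in\R^n_{>0}$.
\end{enumerate}
\end{definition}

The last condition expresses the Hodge--Riemann relations on the primitive parts,
with the signs as in \cite{Sch}. Every polarized mixed twistor structure gives an
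admissible degeneration with $\cL$ independent of $q$. This is its nilpotent orbit.

A harmonic bundle $(E,\overline\partial,\theta,h)$ has the flat connections
$\overline\partial+\partial+z^{-1}\theta+z\theta^*$ for $z\in\C^*$. Their
multivalued flat sections form a bundle $V'$ on $\C^*$, and $h$ induces a pairing $S$
on it. Each point $t$ defines the polarized pure extension $E_t\otimes\cO_{\PP^1}$
of $V'$. Its metrics $h_z$ are the harmonic metric at $t$.

\begin{theorem}\label{mochizuki}
\textup{\cite{Mo1}\cite[theorem 12.22]{Mo2}}
The twistors $E_t\otimes\cO_{\PP^1}$ of a unipotent tame harmonic bundle on
$(\Delta^*)^n$ are the twistors $V(t)$ of an admissible degeneration.
\end{theorem}

Here $\cL$ is the prolongation by growth order, which agrees over $\C^*$ with
Deligne's canonical extension, and $V^{\lim}$ is the limit $S^{can}$ of \cite{Mo2}.

\begin{lemma}\label{normal}
For an admissible degeneration there are a polarized Lefschetz module $H$ and an
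isomorphism $V'\cong H\times\C^*$ under which $S$ and the $N_j$ become those of
$H$, such that for small $q$
\[
V(t)=e^{N(t)}\,\Gamma(q)\,R(F).
\]
Here $\Gamma$ is holomorphic with values in $\cW^\times$, it commutes with $N_j$
when $q_j=0$, and $\Gamma(0)-1$ maps $H_k$ to $\bigoplus_{l<k}H_l$.
\end{lemma}

\begin{proof}
We first split $W$ over $\C$. Consider the sheaf
\[
\cJ_k=W_k(-k\cdot\infty)+\sum_{l<k}W_l\bigl((-l-1)\cdot\infty\bigr).
\]
Its top graded piece is trivial, and the others are sums of copies of $\cO(-1)$.
Hence $H_k:=H^0(\PP^1,\cJ_k)$ maps isomorphically onto
$H^0(\PP^1,\Gr^W_k(-k\cdot\infty))$. We obtain a trivialization
$\varphi:H\otimes\cO_\C\to V^{\lim}_{|\C}$. Since $zN_j$ maps $\cJ_k$ to
$\cJ_{k-2}$, it is given in this trivialization by a constant endomorphism $N_j^0$
of degree $-2$.

Choose a frame $G(z,q)$ of $\cL$ which restricts to $\varphi$ at $q=0$, and regard
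it as a matrix with respect to $\varphi$. For small $q$, the inverse function
theorem gives a factorization $G=G_-G_+$ in $\cW$ which is holomorphic in $q$. The
factor $G_+$ is invertible over $|z|<2$, and $G_-$ is invertible over $|z|>\frac12$
with $G_-(\infty)=1$. Thus $G_-$ is a frame of $\cL$ over $|z|<2$, and $G_-=1$ at
$q=0$. Restrict \eqref{horizontal} to $q_j=0$. This shows that $G_-^{-1}N_j^0G_-$
is holomorphic over $|z|<2$ there. It is also holomorphic over $|z|>\frac12$, with
value $N_j^0$ at $\infty$. So $G_-$ commutes with $N_j^0$ when $q_j=0$.

Next we use the trivialization $\varphi z^P$ of $V'$, in which $N_j=N_j^0$. Let
$a\in H_k$ and $b\in H_{-k}$. The function $S(\varphi a,\varphi b)$ depends only on
the classes in $\Gr^W$, and it is $O(z^{-k})$ both at $0$ and at $\infty$. So it is
a multiple of $z^{-k}$. Because $\lfloor k/2\rfloor-\lfloor-k/2\rfloor=k$, the
pairing on $\Gr^W$ becomes a constant hermitian form $S_0$ in the new
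trivialization. Moreover $\Gr^WV^{\lim}$ becomes $R(F)$. By condition 4,
$(H,S_0,N_j^0)$ is a polarized Lefschetz module.

Finally write $S=S_0(U\cdot,\cdot)$. The loop $U$ is self-adjoint for $S_0$, it
commutes with all $N_j$, and $U-1$ lowers the degree. Its square root $U^{1/2}$,
given by a finite binomial series, has the same three properties. We multiply
coordinates by $U^{1/2}$. Then $S$ becomes $S_0$, and the lemma holds with
$\Gamma=U^{1/2}z^{-P}G_-z^P$.
\end{proof}

\section{The filtration by highest weights}\label{c5}

This chapter contains the main step. Let $H$ be a polarized Lefschetz module. Let
$L$ and $Y$ be $S$-skew endomorphisms of degrees $-2$ and $0$ which belong to a
triple
\[
[Y,L]=-2L,\qquad[Y,L^+]=2L^+,\qquad[L^+,L]=Y .
\]
The element $L^+$ is unique, so it is $S$-skew of degree $2$. Let $\fs$ be the span
of the triple. Denote by $E_k\subset\End H$ the sum of the irreducible
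$\fs$-submodules of highest weight at most $k$. Then $E_0$ is the commutant of
$\fs$, the eigenvalues of $\ad Y$ on $E_k$ lie in $[-k,k]$, and
\[
E_k\cdot E_l\subset E_{k+l},\qquad E_k^\dagger=E_k .
\]
The inclusion is the Clebsch--Gordan rule. Let $\xi$ be a real variable, and put
\[
\cB=\Bigl\{\text{convergent series }\sum_{k\geq0}\xi^kf_k\ \Big|\
f_k\in\cW,\ f_k(z)\in E_k\text{ for all }z\Bigr\}.
\]
This is an algebra which is stable under $\dagger$ and under $\Ad(e^{iL})$. An
element of $\cB$ whose constant term is invertible in $\cW$ is invertible in $\cB$.

\begin{lemma}\label{key}
Let $\delta\in\cB^\times$ and $V_\xi=\delta(\xi)e^{iL}R(F)$. Suppose that
$V_0\in\cP$.
\begin{enumerate}
\item There is a unitary $\eta\in\cB$ with $\eta(0)=1$ and $V_\xi=\eta(\xi)V_0$ for
small $\xi$.
\item Let $\gamma\in\cB^\times$ with
$\|\gamma(0)^\dagger\gamma(0)-1\|_{V_0}<\frac3{16}$. Then
$\xi\mapsto\eps_{V_\xi}(\gamma(\xi))$ belongs to $\cB$.
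\item For $|z|=1$, the eigenspaces of $Y$ are orthogonal for the metric $h_z$ of
$V_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bundle $\End V_0$ is generated at $0$ and at $\infty$, respectively, by
\begin{equation}\label{lattices}
\Ad\bigl(\delta(0)\,e^{iL}z^{-P}\bigr)\End H\qquad\text{and}\qquad
\Ad\bigl((\delta(0)^\dagger)^{-1}e^{-iL}z^{Y_n-P}\bigr)\End H .
\end{equation}
Let $\Omega$ be the Casimir operator of $\fs$, acting on $\End H$. It commutes with
$\Ad(e^{\pm iL})$. It commutes with $\Ad\delta(0)$ and $\Ad\delta(0)^\dagger$,
because $\delta(0)$ takes values in $E_0$. It commutes with $\Ad z^P$ and
$\Ad z^{Y_n}$, because these normalize $\fs$. Therefore $\Omega$ is a holomorphic
endomorphism of the trivial bundle $\End V_0$ on $\PP^1$, and so it is constant in a
global frame. It follows that $\Omega$ commutes with $\Lambda_{V_0}$. Each $E_k$ is
a sum of eigenspaces of $\Omega$, hence
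\[
\Lambda_{V_0}\,\cB\subset\cB .
\]

Let $\cB_\rho$ be the Banach algebra of those elements of $\cB$ for which
$\sum\rho^k\|f_k\|_{V_0}$ is finite. Let $\gamma$ be as in part 2. For small $\rho$,
the element $\gamma^\dagger\gamma-1$ has norm less than $\frac3{16}$ in $\cB_\rho$.
So we can solve \eqref{fixed} for $V=V_0$ by contraction in $\cB_\rho$. By
uniqueness, the value of the solution at a real $\xi$ with $|\xi|<\rho$ is the
solution for $\gamma(\xi)$. Thus $\eps_{V_0}(\gamma)\in\cB$.

Applying this to $\delta(\xi)\delta(0)^{-1}$ proves part 1. Part 2 follows from
\eqref{natural}, since
\[
\eps_{V_\xi}(\gamma)=\eta\,\eps_{V_0}(\eta^{-1}\gamma\eta)\,\eta^{-1}.
\]

For part 3, put $X_\pm=\Ad(e^{\pm iL})L^+=L^+\mp iY+L$. By \eqref{lattices},
$z^{-1}X_+$ and all elements of $z\fs$ are regular at $0$. Likewise $zX_-$ and all
elements of $z^{-1}\fs$ are regular at $\infty$. Hence $z^{-1}X_+$ and $zX_-$ are
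global sections of $\End V_0$. The matrix of $Y=(X_--X_+)/2i$ in an orthonormal
global frame is therefore an odd function of $z$. On the unit circle
$\sigma(z)=-z$, so $Y^\dagger=-Y$ says that this matrix is hermitian.
\end{proof}

\section{The $SL_2$-orbit theorem}\label{c6}

Fix an admissible degeneration in the normal form of lemma \ref{normal}, and apply
theorem \ref{cks} to $H$. Put $d=2\dim H$, $v_j=y_j^{\,d}q_j$ and
\[
K=\{(u,v)\in\R^n\times\C^n\mid 0\leq u_1,\dots,u_{n-1}\leq1,\ u_n=0,\ v=0\}.
\]
Every neighbourhood of the compact set $K$ contains the image of $\Sigma_c$ for
large $c$. We call a function on $\Sigma_c$ \emph{analytic at infinity} if it has
the form $f(u,v)$ with $f$ real analytic in a neighbourhood of $K$.

\begin{theorem}\label{main}
There is a $c$ such that $V(t)$ is polarized pure for $t\in\Sigma_c$ and the
following holds.
\begin{enumerate}
\item There is a unitary loop $g(t)\in\cW$ with
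\[
V(t)=e^{N(x)}\,g(t)\,R\bigl(e^{iN(y)}F\bigr).
\]
For each $\ell\in\Z^n$, the functions $u^{-\ell^+}g_{[\ell]}$ and
$u^{-\ell^+}(g^{-1})_{[\ell]}$ are analytic at infinity. Moreover
$\tau^{-1}g\tau=1+O(y_n^{-1/2})$ uniformly on $\Sigma_c$.
\item Let $|z|=1$, and let $h_t$ be the metric on $V(t)_z=H$. For $a\in H(\ell)$ and
$b\in H(m)$, the function
\[
u^{\min(\ell,m)}\,h_t\bigl(e^{N(x)}a,\,e^{N(x)}b\bigr)
\]
is analytic at infinity. The forms $h_t(e^{N(x)}\tau\,\cdot,\,e^{N(x)}\tau\,\cdot)$
stay in a compact set of positive definite forms.
\item If all $u_j$ are small, then
\[
V(t)=e^{N(x)}\,G(t)\,R\bigl(e^{i\widehat N(y)}F\bigr)
\]
with a unitary loop $G$ which is a convergent power series in $u,v,\overline v$. The
loop $\tau^{-1}G\tau$ is a convergent power series in $s,v,\overline v$ with constant
term $1$.
\end{enumerate}
\end{theorem}

\begin{proof}
There are four steps.

\medskip
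\textbf{(I) Rescaling.}
We treat $s\in\R^n$ and $v\in\C^n$ as independent variables and substitute
$q_i=v_i(s_i\cdots s_n)^{2d}$. Let $\widetilde K$ be the set where
$|s_1|,\dots,|s_{n-1}|\leq1$, $s_n=0$ and $v=0$. Write
\begin{equation}\label{decomp}
\Gamma(q)=\Gamma(0)+\sum_{i=1}^nq_i\,\Gamma_i(q_i,\dots,q_n).
\end{equation}
By lemma \ref{normal}, $\Gamma(0)$ commutes with all $N_j$, and $\Gamma_i$ commutes
with $N_1,\dots,N_{i-1}$. The eigenvalues of each $\ad Y_j$ lie in $[-d,d]$.
Together with \eqref{lowest}, this shows that $\Ad(\tau^{-1})(q_i\Gamma_i)$ is
analytic near $\widetilde K$ and divisible by $(s_i\cdots s_n)^d$. Similarly,
$\Ad(\tau^{-1})\Gamma(0)$ is a polynomial in $s$ which equals $1$ for $s_n=0$. Hence
\[
\gamma(s,v):=\Ad\bigl(e^{iM(s)}\tau^{-1}\bigr)\Gamma(q)
\]
is analytic near $\widetilde K$ and equals $1$ for $s_n=0$.

Put $R_s=R(e^{iM(s)}F)$. The isometry $\tau$ fixes $R(F)$, so on $\Sigma_c$ we have
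\begin{equation}\label{rescaled}
\tau^{-1}e^{-N(x)}V(t)=\gamma(s,v)R_s,\qquad
\tau^{-1}R\bigl(e^{iN(y)}F\bigr)=R_s .
\end{equation}

\medskip
\textbf{(II) Factorization.}
By lemma \ref{faces}, $R_s\in\cP$ for all $s$, and the Hodge decomposition gives
orthonormal frames which are locally analytic in $s$. As $\widetilde K$ is compact,
lemma \ref{iwasawa} applies on a neighbourhood $\mathcal U$ of $\widetilde K$. We
choose $\mathcal U$ convex and invariant under the sign changes $s_j\mapsto-s_j$. We
obtain a real analytic family of unitary loops
\[
\eps(s,v)=\eps_{R_s}(\gamma(s,v)),\qquad\gamma R_s=\eps R_s\in\cP,
\]
with $\eps=1$ for $s_n=0$. The metric $\widetilde h$ on the fibre of $\gamma R_s$ at
$z$ is real analytic and positive definite on $\mathcal U$. Put
$g=\tau\eps\tau^{-1}$. By \eqref{rescaled}, this proves the purity, the formula and
the last claim in part 1, and the last claim in part 2.

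\medskip
\textbf{(III) Orders of vanishing.}
We claim that along the wall $s_j=0$
\begin{equation}\label{orders}
(\eps^{\pm1})_{[\ell]}=O\bigl(|s_j|^{|\ell_j|}\bigr),\qquad
\widetilde h(a,b)=O\bigl(|s_j|^{|\ell_j-m_j|}\bigr)
\end{equation}
for $a\in H(\ell)$ and $b\in H(m)$. This is the vanishing of certain Taylor
coefficients in $s_j$. By continuity, it suffices to prove it at the points of the
wall where $s_k\neq0$ for all $k\neq j$. Fix these $s_k$ and $v$, and put
\[
\xi=s_j,\qquad Y=Y_j,\qquad L=\sum_{i\leq j}M_i(s),\qquad L'=\sum_{i>j}M_i(s).
\]
The endomorphism $L$ does not depend on $\xi$. It is obtained from a positive linear
combination of $N_1,\dots,N_j$ by applying $\Ad(\tau_j^{-1})$, where
$\tau_j=\prod_{k\neq j}s_k^{Y_k}$. By theorem \ref{cks}, the pair $(L,Y)$ satisfies
the assumptions of chapter \ref{c5}.

Suppose that $f\in\cW$ does not depend on $\xi$ and commutes with $N_1,\dots,N_j$.
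Then $\Ad(\tau_j^{-1})f$ commutes with $L$. Its component of weight $-k$ for $\ad Y$
is a lowest weight vector, so it lies in $E_k$. In $\Ad(\tau^{-1})f$, this component
is multiplied by $\xi^k$. Therefore $\Ad(\tau^{-1})f\in\cB$.

This applies to $\Gamma(0)$, and to $y_iN_i$ and $q_i\Gamma_i$ for $i>j$. For
$i\leq j$, the term $\Ad(\tau^{-1})(q_i\Gamma_i)$ is divisible by $\xi^d$, and it lies
in $\cB$ because $E_d=\End H$. By \eqref{decomp}, and since $L$ commutes with $L'$,
we conclude that
\[
e^{iL'}\in\cB^\times,\qquad\gamma\in\cB^\times .
\]
Hence lemma \ref{key} applies to both families
\[
R_s=e^{iL'}e^{iL}R(F)\qquad\text{and}\qquad
\gamma R_s=\bigl(\gamma e^{iL'}\bigr)e^{iL}R(F).
\]

Part 2 of the lemma, for the first family, gives $\eps\in\cB$ and so
$\eps^{-1}=\eps^\dagger\in\cB$. The weight $\ell_j$ occurs in $E_k$ only if
$k\geq|\ell_j|$. This is the first estimate in \eqref{orders}.

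Part 1, for the second family, gives
$\widetilde h(a,b)=\widetilde h_{|\xi=0}(\eta(z)^{-1}a,\eta(z)^{-1}b)$ with
$\eta^{-1}\in\cB$. The components of $\eta^{-1}a$ and $\eta^{-1}b$ of weight $r$ for
$Y$ vanish at least to the orders $|r-\ell_j|$ and $|r-m_j|$. By part 3, components
of different weights are orthogonal. The triangle inequality now gives the second
estimate.

\medskip
\textbf{(IV) Parity.}
The isometry $J_j=(-1)^{Y_j}$ fixes $R(F)$. Replacing $s_j$ by $-s_j$ replaces
$\tau$ by $J_j\tau$ and does not change $y$ or $q$. So it conjugates $M$ and $\gamma$
by $J_j$. By \eqref{natural} it also conjugates $\eps$ by $J_j$, and it transports
$\widetilde h$ by $J_j$. Together with \eqref{orders}, this shows that
\[
s^{-|\ell|}(\eps^{\pm1})_{[\ell]}\qquad\text{and}\qquad
s^{-|\ell-m|}\,\widetilde h(a,b)
\]
are analytic on $\mathcal U$ and even in every $s_j$. They are therefore analytic
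functions of $(u,v)$ near $K$. Now
\[
(g^{\pm1})_{[\ell]}=s^\ell(\eps^{\pm1})_{[\ell]},\qquad
h_t\bigl(e^{N(x)}a,e^{N(x)}b\bigr)=s^{-\ell-m}\,\widetilde h(a,b),
\]
and we have $\ell+|\ell|=2\ell^+$ and $\ell+m-|\ell-m|=2\min(\ell,m)$. This proves
parts 1 and 2. For part 3 take $G=g\,g^H$, with $g^H$ from theorem \ref{cks}.
\end{proof}

Theorems \ref{intro1} and \ref{intro2} follow from theorems \ref{mochizuki} and
\ref{main}.

\bigskip

\textbf{Remarks:}
\begin{enumerate}
\item Steps (I) and (II) show that $\tau^{-1}g\tau$ tends to $1$. This leading order
information corresponds to the approximations in \cite{Mo3}. It does not imply that
$g$ is bounded, because $g_{[\ell]}=s^\ell\eps_{[\ell]}$ and $\ell$ may be negative.
That is supplied by step (III).
\item For a nilpotent orbit in one variable, write $g=\sum g_ky^{-k}$. The component
of $g_k$ of weight $\ell$ lies in $E_{2k-\ell}$. Hence $(\ad N)^{k+1}g_k=0$, which is
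Schmid's condition on the coefficients.
\end{enumerate}

\section{Remarks on applications}\label{c7}

Let $X$ be a smooth projective variety and $D\subset X$ a simple normal crossing
divisor. Let $\mathbb L$ be a local system of free abelian groups of rank $r$ on
$X\setminus D$. Assume that $\mathbb L_\C$ is semisimple and that the monodromy
around the components of $D$ is unipotent. By \cite{JZ} and \cite[part 5]{Mo2},
$\mathbb L_\C$ underlies a tame harmonic bundle which is unipotent along $D$. A
harmonic metric $h$ of this kind which comes from a scalar product on
$\mathbb L_\R$ defines a harmonic map
\[
\Phi:X\setminus D\longrightarrow GL_r(\Z)\backslash GL_r(\R)/O(r).
\]

\begin{corollary}\label{siegel}
Near a point of $D$, the lift of $\Phi$ maps the region $|x_j|\leq1$, $y_j\geq c$
into a finite union of Siegel sets if $c$ is large. The map $\Phi$ is definable in
$\R_{\mathrm{an,exp}}$, for the definable structure on the target given in
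\cite{BKT}.
\end{corollary}

\begin{proof}
After adding coordinate hyperplanes with trivial monodromy, we may assume that the
neighbourhood is $(\Delta^*)^n$. The values of $\Phi$ on these hyperplanes are
recovered by continuity. The region is a union of $n!$ sectors, so it suffices to
treat $\Sigma_c$.

We use the fibre $z=1$. The spaces
$W_\ell=\bigcap_jW^j_{\ell_j}=\bigoplus_{m\leq\ell}H(m)$ are rational. Choose in each
$W_\ell$ a rational complement to $\sum_{m\leq\ell,\,m\neq\ell}W_m$. This gives a
rational basis $(e_a)$ with weights $\ell(a)$. The $N_j$ preserve each $W_\ell$, and
$u_j\leq1$. So part 2 of theorem \ref{main} gives
\[
|h(e_a,e_b)|\leq C\,u^{-\min(\ell(a),\ell(b))}.
\]
The vectors $s^{\ell(a)}\tau^{-1}e^{-N(x)}e_a$ are bounded and have constant nonzero
determinant. By the last claim of part 2, the Gram matrix of the vectors
$s^{\ell(a)}e_a$ stays in a compact set of positive definite matrices. With a new
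constant $C$, it follows that
\[
|h(e_a,e_b)|\leq C\min\bigl(h(e_a,e_a),h(e_b,e_b)\bigr),\qquad
\prod_ah(e_a,e_a)\leq C\det\bigl(h(e_a,e_b)\bigr).
\]
For one of the $r!$ orderings of the basis, the numbers $h(e_a,e_a)$ increase. Then
$h$ is $C$-reduced for this ordered basis, and such forms lie in a Siegel set
(compare \cite[chapter 4]{BKT}).

The functions $u_j$ and $v_j$ are definable for $|x_j|\leq1$, and so is every
function which is analytic at infinity. By part 2 of theorem \ref{main}, the lift of
$\Phi$ is definable. The quotient map is definable on each Siegel set. Since $X$ is
compact and $\Phi$ is real analytic on $X\setminus D$, the corollary follows.
\end{proof}

We return to TERP-structures. A polarized pure TERP-structure of weight $w$ has a
connection in the variable $z$. In a global frame, the constant term of
$\nabla_{z\partial_z}$ is $\frac w2-\cQ$, where $\cQ$ is the new supersymmetric index
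of \cite{CFIV}; see \cite[chapter 3]{HS}. A tame variation of such structures has
nilpotent residues, and its parabolic weights are given by its monodromy
\cite[chapter 6]{HS}. So it is unipotent if its monodromy around the divisor is.
Mochizuki \cite{Mo3} showed that the eigenvalues of $\cQ$ converge at the origin. We
obtain the complete expansion.

\begin{corollary}\label{index}
Consider a tame variation of polarized pure TERP-structures on $(\Delta^*)^n$ with
unipotent monodromy around the divisor. The coefficients of the characteristic
polynomial of $\cQ$ are analytic at infinity.
\end{corollary}

\begin{proof}
In the trivialization of lemma \ref{normal}, write
$\nabla_{z\partial_z}=z\partial_z+B(z)$. By flatness, $B$ commutes with all $N_j$.
By \eqref{lowest}, $\Ad(\tau^{-1})B$ is a polynomial in $s$. Let $\Psi_s$ be a local
analytic family of global frames of $R_s$. Then $e^{N(x)}\tau\eps\Psi_s$ is a global
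frame of $V(t)$. In this frame, $\frac w2-\cQ$ is the constant term in $z$ of
\[
(\eps\Psi_s)^{-1}\bigl(z\partial_z+\Ad(\tau^{-1})B\bigr)(\eps\Psi_s).
\]
Its characteristic polynomial does not depend on $\Psi_s$ and is analytic on
$\mathcal U$. As in step (IV), it is even in each $s_j$.
\end{proof}

\textbf{Remarks:}
\begin{enumerate}
\item The nilpotent orbits of regular singular TERP-structures and all Sabbah orbits
are tame \cite[chapter 4]{HS}. If their monodromy is quasi-unipotent, then theorem
\ref{main} and corollary \ref{index} apply on a finite covering. By
\cite[chapter 11]{HS}, this includes the family $\mathit{TERP}(r\cdot f)$ for
$r\to\infty$ when $f$ is a germ with an isolated singularity, and for $r\to0$ when
$f$ is a tame function.
\item For an irregular nilpotent orbit, the eigenvalues of $\cQ$ differ from those of
the sum of its regular singular pieces by exponentially small terms \cite{Mo3}. If
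these pieces have quasi-unipotent monodromy, then corollary \ref{index} describes the
characteristic polynomial up to such terms.
\end{enumerate}

\end{document}
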